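\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\M}{{\mathfrak M}}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\title[Two squares and $k$ $k$-th powers]{Smooth Weyl sums, Maa{\ss} forms and Waring's problem for two squares and $k$ $k$-th powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $k\geq5$, all sufficiently large integers are sums of two squares and $k$ positive $k$-th powers. The same holds for two squares and any higher powers whose reciprocal exponents add up to at least $1$, if one exponent is at least $5$, and in infinitely many cases in which they add up to less than $1$. The proof combines a matrix-valued form of efficient differencing with bounds for Fourier coefficients of Maa{\ss} forms.
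\end{abstract}
\maketitle

\section{Introduction}

For integers $k_1,\ldots,k_t\geq3$, let $R(n)$ be the number of solutions in positive integers of
\begin{align}\label{eq:main}
x_1^2+x_2^2+y_1^{k_1}+\dots+y_t^{k_t}=n,
\end{align}
and put $\sigma=\sum_j1/k_j$. One expects $R(n)$ to be about $n^{\sigma}$. The circle method expresses $R(n)$ as the integral of a theta series of weight one against a product of Weyl sums. Even with square-root cancellation in every factor, the integrand has size $n^{(1+\sigma)/2}$. An estimate by absolute values therefore requires $\sigma>1$. This is the convexity barrier. For results above it, see Hooley \cite{Ho1} and Br\"udern \cite{Br1}.

The published unconditional results with $\sigma\leq1$ known to us all require two cubes. Linnik \cite{Lin} and Hooley \cite{Ho2} treated two squares and three cubes. Golubeva \cite{Go}, Wooley \cite{Wo3} and Waibel \cite{Wa} use the identity $(a+b)^3+(a-b)^3=2a^3+6ab^2$ to pass to a ternary quadratic form, and then bound Fourier coefficients of cusp forms of weight $3/2$. For example, Waibel solves \eqref{eq:main} if $k_1=k_2=3$, the other exponents are not all even, and $\prod_{j\geq3}(1-1/k_j)<58/81$. Friedlander and Wooley \cite{FW} use another identity to treat three biquadrates, assuming the generalized Riemann hypothesis and the Elliott--Halberstam conjecture.

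In this paper we reach and cross the barrier without any such identity. The first ingredient is a mean value estimate. For $r\geq1$ and $V>k$, let $\cV_i$ be the set of primes in $(2^{i-1}V,2^iV]$, and put
\begin{align}\notag
\cA=\cA(V,r)=\{v_1\cdots v_r : v_i\in\cV_i\},\qquad P=V^r .
\end{align}
For fixed $r$ the set $\cA$ consists of $\asymp P(\log P)^{-r}$ integers of size $\asymp P$.

\begin{thm}\label{moments}
For $k\geq3$ one has
\begin{align}\label{eq:mom1}
\Big\|\sum_{x\in\cA}e(\alpha x^k)\Big\|_{L^{k+1}[0,1]}\ll_{k,r}P^{1/2}V^{k+1}.
\end{align}
Let $k\geq5$ and $1\leq T\leq P^{1/(2k^2)}$, and suppose that $w:\cA\to\C$ satisfies
\begin{align}\label{eq:W}
\sum_{x\equiv\xi\ (\mathrm{mod}\ q)}|w(x)|^2\leq\frac Pq+T
\end{align}
for all $q\geq1$ and all $\xi$. Then
\begin{align}\label{eq:mom2}
\Big\|\sum_{x\in\cA}w(x)e(\alpha x^k)\Big\|_{L^{k-1}[0,1]}\ll_{k,r}P^{1/2}V^{k}.
\end{align}
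\end{thm}

For large $r$ both bounds are $P^{1/2+\eps}$. The proof builds on the efficient differencing of Vaughan \cite{Va1} and Wooley \cite{Wo1}, in the form for fractional moments given in \cite{Wo2}. We apply it to matrices of Weyl sums, whose rows and columns are indexed by residue classes to two coprime moduli. Factors of smooth variables are also central to the recent linear bound for $G(k)$ of Chow and Dietmann \cite{CD}, whose results we do not use.

No mean value estimate can overcome the convexity barrier by itself. Combining Theorem \ref{moments} with the spectral theory of $\Gamma_0(4)$, we obtain our main result.

\begin{thm}\label{main}
Suppose that $\sigma\geq1$ and $\max_jk_j\geq5$. Then $R(n)\gg n^{\sigma-\eps}$ for all sufficiently large $n$. In particular, for every $k\geq5$ all sufficiently large $n$ are of the form
\begin{align}\notag
n=x_1^2+x_2^2+y_1^k+\dots+y_k^k
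\end{align}
with positive integers $x_i,y_j$.
\end{thm}

This extends Linnik's theorem on three cubes to all exponents $k\geq5$. The argument does not cover $k=4$. Since it saves a power of $n$, it also applies below the barrier.

\begin{thm}\label{below}
For each $k\geq5$ there is $\delta=\delta(k)>0$ with the following property. If $k_1=k\geq\max(k_2,k_3)$,
\begin{align}\notag
\sigma>1-\delta\qquad\text{and}\qquad\sum_{j=1}^t\frac1{k_j(k_j+1)}\geq\frac1{k+1},
\end{align}
then \eqref{eq:main} is solvable in positive integers for all sufficiently large $n$.
\end{thm}

For instance, there is an absolute constant $\delta>0$ such that
\begin{align}\notag
x_1^2+x_2^2+x_3^3+x_4^4+x_5^6+\sum_jy_j^{l_j}
\end{align}
represents all large integers for any exponents $l_j\geq3$ with $\sum_j1/l_j>1/4-\delta$. We have not computed $\delta$.

We briefly describe the source of the saving when $\sigma=1$ and $k_1=k$. We let $y_1$ run over its full range and impose $y_j^{k_j}\ll n/T$ for $j\geq2$, where $T$ is a small power of $n$. This diminishing range costs a factor $T^{1/2-1/(2k)}$ relative to the main term. In return, the product of the theta series and the first Weyl sum may be averaged over a piece of a horocycle of length $T$. By \eqref{eq:mom2} and bounds for Hecke eigenvalues, this average gains $T^{-1/2}$ in $L^{(k+1)/2}$. The other $t-1$ sums are controlled in the dual norm, because \eqref{eq:mom1} reaches the exponent $k+1$ and not just $k$.

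\section{Theta series and Maa{\ss} forms}

The series
\begin{align}\notag
\Theta(z)=\sum_{x_1,x_2\in\Z}e\big((x_1^2+x_2^2)z\big)=\sum_{m\geq0}r_2(m)e(mz)
\end{align}
is a modular form of weight one and character $\chi_{-4}$ for $\Gamma=\Gamma_0(4)$. Let $\Ht(z)=\max_{\gamma\in SL_2(\Z)}\operatorname{Im}\gamma z$. This function exceeds $1/2$ and is smooth where it exceeds $1$. Its logarithm is $1$-Lipschitz for the hyperbolic distance. We have
\begin{align}\label{eq:theta}
|\Theta(z)|^2\ll\Ht(z)/\operatorname{Im}z
\end{align}
and, for $X\geq2$,
\begin{align}\label{eq:ht}
\Ht(\alpha+i/X)=\max_{d\geq1,\ (a,d)=1}\big(X(d\alpha-a)^2+d^2/X\big)^{-1}.
\end{align}
For $1/2\leq Y\leq X$ put $\M_X(Y)=\{\alpha\in\R/\Z:\Ht(\alpha+i/X)\geq Y\}$. Every $\alpha$ in this set has a reduced approximation $a/d$ with
\begin{align}\label{eq:approx}
d\leq R,\qquad|d\alpha-a|\leq R/X,\qquad\text{where }R=(X/Y)^{1/2}.
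\end{align}
In particular, $\M_X(Y)$ has measure $O(1/Y)$.

\begin{lemma}\label{height}
For $2\leq H\leq n$ one has
\begin{align}\notag
H\int_{|\lambda|\leq1/H}\Ht(\alpha+\lambda+i/n)\,d\lambda\ll\Ht(\alpha+i/H)\log n.
\end{align}
\end{lemma}
\begin{proof}
Apply \eqref{eq:ht} to the integrand. Only fractions with $d^2\leq2n$ can attain the maximum. If $|\alpha-a/d|>2/H$, the corresponding term is at most $4/(n(d\alpha-a)^2)\ll\Ht(\alpha+i/H)$. Each other fraction contributes at most $\pi H/d^2\ll\Ht(\alpha+i/H)$ to the left-hand side, and there are $O(1+D^2/H)$ of these with $D\leq d<2D$. Summing over dyadic $D$ gives the claim.
\end{proof}

In $G=SL_2(\R)$ let $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $a(y)=\operatorname{diag}(y^{1/2},y^{-1/2})$. Fix a basis of the Lie algebra and a sufficiently large absolute constant $A$. For a smooth function $\phi$ on $G$, let $\cS(\phi)$ be the largest supremum norm of its left-invariant derivatives of order at most $A$ with respect to this basis. We need the following standard consequence of spectral theory.

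\begin{lemma}\label{spectral}
There is a function $\Lambda:\Z\setminus\{0\}\to[0,\infty)$ with $\sum_{0<|h|\leq X}\Lambda(h)^8\ll X^{1+\eps}$ such that
\begin{align}\notag
\int_0^1\phi(u(x)a(y))e(hx)\,dx\ll\cS(\phi)\,y^{1/2-\eps}\Lambda(h)
\end{align}
for all smooth $\phi$ on $\Gamma\backslash G$, all $h\neq0$ and all $0<y\leq1$.
\end{lemma}
\begin{proof}
We expand $\phi$ spectrally, as in \cite[Section 2]{BH}. Let $\pi$ be a cuspidal representation of conductor dividing $4$, with analytic conductor $C(\pi)$ and normalized Hecke eigenvalues $\lambda_\pi$. The component $\phi_\pi$ contributes
\begin{align}\notag
\sum_{d\mid(h,4)}\lambda_\pi(|h|/d)\,|h|^{-1/2}\,W_{\pi,d}(-hy),
\end{align}
where $W_{\pi,d}$ lies in the Kirillov model of $\pi_\infty$. The group $\Gamma_0(4)$ has no exceptional spectrum \cite[Chapter 11]{Iw}, so $\pi_\infty$ is tempered. Hence $W_{\pi,d}(y)$ is bounded by $|y|^{1/2-\eps}$ times an $L^2$ Sobolev norm of $\phi_\pi$ of bounded order; see \cite[Section 2]{BH} and \cite[Proposition 3.2.3]{MV}. Applying the Casimir operator repeatedly, we bound this norm by $C(\pi)^{-B}\cS(\phi)$, where $B$ is large if $A$ is. The Eisenstein series are treated in the same way, with the divisor function $\tau(h)$ in place of $\lambda_\pi$, and constants do not contribute. So we may take
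\begin{align}\notag
\Lambda(h)=\tau(h)+\sum_\pi C(\pi)^{-B}\sum_{d\mid(h,4)}|\lambda_\pi(|h|/d)|.
\end{align}
By Minkowski's inequality and Weyl's law, it remains to show that $\sum_h|\lambda_\pi(h)|^8h^{-1-\eps}\ll C(\pi)^{O(1)}$. For odd $p$ let $\alpha_p$ be the larger Satake parameter. By \cite{Ki} and its appendix by Kim and Sarnak, $\Sym^4\pi$ is automorphic and $|\alpha_p|\leq p^{7/64}$. As $|\lambda_\pi(p^j)|\leq(j+1)|\alpha_p|^j$, the Euler factor at $p$ is
\begin{align}\notag
1+O\big(|\alpha_p|^8p^{-1-\eps}\big)=1+O\big((1+|\lambda_{\Sym^4\pi}(p)|^2)p^{-1-\eps}\big).
\end{align}
The series is thus bounded by a fixed power of $\zeta(1+\eps)L(1+\eps,\Sym^4\pi\times\Sym^4\pi)$, and this product is $O(C(\pi))$ by \cite{Li}.
\end{proof}

\section{Proof of Theorem 1}

In this section, implied constants depend on $k$ and $r$. We consider matrices $F(\alpha)$ with finitely many non-zero entries, each a trigonometric polynomial with rational frequencies. Let $\Tr$ denote the mean value over $\alpha\in\R$ of the trace, and put
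\begin{align}\notag
|F|=(F^*F)^{1/2},\qquad\|F\|_p=(\Tr|F|^p)^{1/p}.
\end{align}
These norms satisfy H\"older's inequality. They are unchanged by transposition, by permutations of rows or columns, and by dilations of $\alpha$.

\begin{lemma}\label{step}
Let $p\geq4$ and $F=\sum_{v\in\cV}X_v$. Then either
\begin{align}\label{eq:alt1}
\|F\|_p^2\ll_p\Big\|\sum_vX_v^*X_v\Big\|_{p/2}+\Big\|\sum_vX_vX_v^*\Big\|_{p/2},
\end{align}
or there is a partition $\cV=\cN\sqcup\cD$ such that $F_1=\sum_{v\in\cN}X_v$ satisfies
\begin{align}\label{eq:alt2}
\|F\|_p^p\ll_p|\cV|^{p-3}\sum_{v\in\cD}\Tr\big(F_1^*F_1|X_v|^{p-2}\big).
\end{align}
\end{lemma}
\begin{proof}
By the non-commutative Khintchine inequality \cite{LP}, there are signs for which $\|\sum_v\pm X_v\|_p^2$ is bounded by a constant times the right-hand side of \eqref{eq:alt1}. Let $\cN$ and $\cD$ carry the positive and the negative signs, and put $F_2=F-F_1$. If $\|F_1-F_2\|_p\geq\frac14\|F\|_p$, then \eqref{eq:alt1} holds. Otherwise $\|F_1\|_p\geq\frac38\|F\|_p$ and $\|F_1-F_2\|_p\leq\frac23\|F_1\|_p$. With the polar decomposition $F_1=U|F_1|$ and $\theta=2/(p-2)$, H\"older's inequality then gives
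\begin{align}\notag
\tfrac13\|F_1\|_p^p\leq\big|\Tr\big(|F_1|^{p-1}U^*F_2\big)\big|\leq\|F_1\|_p^{p-1-\theta}\sum_{v\in\cD}\big\|X_v|F_1|^\theta\big\|_{p-2}.
\end{align}
The Lieb--Thirring inequality \cite{Ar} states that $\tr(BAB)^s\leq\tr(B^sA^sB^s)$ for positive semidefinite $A,B$ and $s\geq1$. For $s=(p-2)/2$ it yields
\begin{align}\notag
\big\|X_v|F_1|^\theta\big\|_{p-2}^{p-2}\leq\Tr\big(|F_1|^2|X_v|^{p-2}\big).
\end{align}
Since $(1+\theta)(p-2)=p$, we obtain \eqref{eq:alt2} by H\"older's inequality in $v$.
\end{proof}

All our matrices have the form
\begin{align}\label{eq:array}
F(\alpha)=\sum_{\zeta\in Z}w(\zeta)e(\alpha\zeta^k)E_{\rho(\zeta),\gamma(\zeta)},
\end{align}
where $Z$ is a finite set of positive rationals, $\rho(\zeta)$ and $\gamma(\zeta)$ are the row and the column of $\zeta$, and $E_{\rho,\gamma}$ is a matrix unit. Suppose that each row contains at most $N_1$ elements of $Z$, and that the sum of $|w|^2$ over each column is at most $N_2$. By Cauchy--Schwarz, the operator norm of $F(\alpha)$ is at most $(N_1N_2)^{1/2}$. Hence
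\begin{align}\label{eq:schur}
\|F\|_p^p\leq(N_1N_2)^{(p-2)/2}\|F\|_2^2=(N_1N_2)^{(p-2)/2}\sum_{\zeta\in Z}|w(\zeta)|^2.
\end{align}

\begin{proof}[Proof of \eqref{eq:mom1}]
Let $p=k+1$. For a set $S$ of primes, let $\Z_S$ be the ring of rationals whose denominator has no prime factor in $S$. Write $F[Z,S,S']$ for the matrix \eqref{eq:array} with $w=1$ in which the row of $\zeta$ is $\zeta^k\in\Q/\Z_S$ and the column is $\zeta^k\in\Q/\Z_{S'}$. If $v\notin S\cup S'$ is a prime, then $F[vZ,S,S'](\alpha)$ arises from $F[Z,S,S'](v^k\alpha)$ by permutations of rows and columns that do not depend on $Z$.

A \emph{state} is a product set $Z=Z_1\cdots Z_r$ in which each index $i$ is of one of the following types:
\begin{itemize}
\item \emph{free}, with $Z_i=\cV_i$;
\item \emph{removed}, with $Z_i=\{1\}$;
\item a \emph{row index} or a \emph{column index}, with $Z_i=\{v'/v:v'\in\cN_i,\ v\in\cD_i\}$ for a partition $\cV_i=\cN_i\sqcup\cD_i$.
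\end{itemize}
Let $S$ and $S'$ be the unions of the $\cD_i$ over the row indices and the column indices respectively, and let $F=F[Z,S,S']$. Suppose that there are $l$ free indices, $a$ row indices and $b$ column indices. Put $c=a+b$ and $\Delta=l-c(k-3)/2$. We show by induction on $l$ that
\begin{align}\label{eq:claim1}
\|F\|_p\ll V^{N},\qquad N=\frac l2-\frac{(p-6)c}4+k+1,
\end{align}
whenever $|a-b|\leq1$ and $\Delta\geq-k$. For $l=r$ this is \eqref{eq:mom1}.

First let $\Delta\leq0$, which includes the case $l=0$. Write $\zeta=z/(dd')$ in lowest terms, where $d\asymp V^a$ is composed of primes in $S$, $d'\asymp V^b$ is composed of primes in $S'$, and $z\ll V^{l+c}$. The row of $\zeta$ determines $d$ and the unit $(z/d')^k$ modulo $d^k$. It therefore confines $(z,d')$ to one of at most $k^a$ lattices of determinant $d^k$. A box of area $\mathcal B$ centered at the origin contains $O(1+\mathcal B/d^k)$ points of such a lattice with coprime coordinates. Since $l+c+b-ka\leq\Delta+(k+1)/2$, each row contains $O(V^{(k+1)/2})$ elements, and the same is true for columns. By \eqref{eq:schur},
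\begin{align}\notag
\|F\|_p\ll V^{(l+2c)/p+(k+1)/2},\qquad\text{where}\quad\frac{l+2c}p=\frac l2-\frac{(p-6)c}4-\frac{p-2}{2p}\Delta.
\end{align}
As $\Delta\geq-k$, this implies \eqref{eq:claim1}.

Now let $\Delta>0$. After a transposition we may assume that $a\leq b$. Choose a free index $i$, let $Z'$ be the state in which it is removed, and put $X=F[Z',S,S']$. We apply Lemma \ref{step} to $F=\sum_{v\in\cV_i}X_v$ with $X_v=F[vZ',S,S']$. By induction, $\|X_v\|_p=\|X\|_p\ll V^{N-1/2}$. In the case \eqref{eq:alt1}, the triangle inequality gives $\|F\|_p\ll V^{1/2}\|X\|_p\ll V^N$.

In the case \eqref{eq:alt2}, put $G_v=F[v^{-1}\cN Z',S,S']$ for $v\in\cD$. Dilation by $v$ shows that
\begin{align}\notag
\Tr\big(F_1^*F_1|X_v|^{p-2}\big)=\Tr\big(G_v^*G_v|X|^{p-2}\big).
\end{align}
Let $D$ be the least common denominator of the $\zeta^k$ with $\zeta\in Z'$. It is coprime to $v$ and is a period of $X$. On the right-hand side we replace $\alpha$ by $\alpha+jD$ and average over $j$ modulo $v^k$. This retains exactly those terms $e(\alpha(\zeta'^k-\zeta^k))$ of $G_v^*G_v$ for which $\zeta'^k-\zeta^k$ is integral at $v$. The sum of these terms over $v\in\cD$ is $F_+^*F_+$, where $F_+$ belongs to the state in which $i$ has become a row index with partition $\cN\sqcup\cD$. By induction, $\|F_+\|_p\ll V^{N-1/2-(p-6)/4}$. Thus
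\begin{align}\notag
\|F\|_p^p\ll V^{p-3}\Tr\big(F_+^*F_+|X|^{p-2}\big)\leq V^{p-3}\|F_+\|_p^2\|X\|_p^{p-2}\ll V^{pN},
\end{align}
which proves \eqref{eq:claim1}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:mom2}]
Let $p=k-1\geq4$. The weight prevents us from averaging over $v$, and we make fuller use of \eqref{eq:alt1} instead. A state is now a set $Z=Z_1\cdots Z_r\subseteq\cA$ in which each index $i$ is of one of the following types:
\begin{itemize}
\item \emph{free}, a \emph{row label} or a \emph{column label}, with $Z_i=\cV_i$;
\item \emph{frozen}, with $Z_i$ a single prime of $\cV_i$;
\item a \emph{row index} or a \emph{column index}, with $Z_i\subset\cV_i$ and a chosen prime $q_i\in\cV_i\setminus Z_i$.
\end{itemize}
Let $F$ be the matrix \eqref{eq:array} in which the row of $x=v_1\cdots v_r$ records $v_i$ for each row label $i$, and $x^k$ modulo $q_i^k$ for each row index $i$. Columns are defined in the same way. Suppose that there are $s$ frozen indices, $a$ row indices and $b$ column indices. Put
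\begin{align}\notag
c=a+b,\qquad L=r-s,\qquad\Delta=L-\frac{kc}2,\qquad\mu=\frac{p-2}4\Big(1+\frac1{2k}\Big).
\end{align}
We show by induction on the number of free indices that
\begin{align}\label{eq:claim2}
\|F\|_p\ll V^N,\qquad N=\frac L2-\mu c+\frac s{4k}+k,
\end{align}
whenever $|a-b|\leq1$ and $\Delta\geq-k$. If all indices are free, this is \eqref{eq:mom2}.

Suppose that $\Delta>0$ and that $i$ is free. We may assume that $a\leq b$. Apply Lemma \ref{step}, with $X_v$ obtained by freezing $i$ at $v\in\cV_i$. The two terms in \eqref{eq:alt1} are the squared norms of the matrices in which $i$ has become a row label or a column label. These have the same $N$, so \eqref{eq:claim2} follows. In the case \eqref{eq:alt2}, choose the $v\in\cD$ with the largest term. The matrix $X_v$ has period $v^{-k}$. Averaging over the shifts $j/v^k$ turns $F_1^*F_1$ into $F_+^*F_+$, where in $F_+$ the index $i$ is a row index with $Z_i=\cN$ and $q_i=v$. Hence
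\begin{align}\notag
\|F\|_p^p\ll V^{p-2}\|F_+\|_p^2\|X_v\|_p^{p-2}\ll V^{p-2+2(N-\mu)+(p-2)(N-\frac12+\frac1{4k})}=V^{pN}.
\end{align}

It remains to treat the states with $\Delta\leq0$ or without free indices. Let there be $L'$ row labels and $L''$ column labels. After a transposition we may assume that $L'\geq L''$. The elements of a row are multiples of a fixed integer of size $\asymp V^{s+L'}$, and they lie in at most $k^a$ classes to a coprime modulus of size $\asymp V^{ka}$. Applying the same remark to columns and using \eqref{eq:W}, we may take
\begin{align}\notag
N_1\ll1+V^{\Delta-L'+k/2},\qquad N_2\ll T+V^{\Delta-L''+k/2}.
\end{align}
Also $\sum_{x\in Z}|w(x)|^2\ll V^L+T$. If $\Delta\leq0$, then $N_1N_2\ll TV^{\Delta+2k}$. If $\Delta>0$ and no index is free, then $L'+L''=L-c\geq\Delta$, and so
\begin{align}\label{eq:N1N2}
N_1N_2\ll V^{\Delta+k}\big(1+TV^{-\min(\Delta,L')}\big).
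\end{align}
In both cases \eqref{eq:schur} gives
\begin{align}\label{eq:end}
\|F\|_p\ll T^{1/2}V^{\frac L2-\frac{(p-2)kc}{4p}+k}\leq T^{1/2}V^{N-\frac{c+s}{4k}},
\end{align}
because $\frac{(p-2)k}{4p}-\mu=\frac{p-2}4\big(\frac1{k-1}-\frac1{2k}\big)\geq\frac1{4k}$. If $c+s\geq r/k$, then \eqref{eq:claim2} follows from $T\leq V^{r/(2k^2)}$. If $c+s<r/k$, then $L\geq\Delta>r/2$. In this case no index is free and $L'>2r/5$. Thus $T\leq V^{\min(\Delta,L')}$, and \eqref{eq:N1N2} shows that \eqref{eq:end} holds without the factor $T^{1/2}$. This proves \eqref{eq:claim2} and completes the proof of Theorem \ref{moments}.
\end{proof}

\section{An Application}

We first restrict \eqref{eq:mom1} to the sets $\M_X(Y)$. The first bound below follows an idea of Liu and Zhao \cite{LZ} and of Br\"udern and Wooley \cite{BW}. The second is a case of Br\"udern's pruning lemma \cite{Br2}.

\begin{lemma}\label{prune}
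Fix integers $k\geq3$ and $\kappa\geq1$, and let $f(\alpha)=\sum_{x\in\cA}e(\alpha(\kappa x)^k)$. Let $X\asymp P^k$, $1/2\leq Y\leq X$ and $R=(X/Y)^{1/2}$. Then
\begin{align}
Y\int_{\M_X(Y)}|f|^{k+1}\,d\alpha&\ll V^{(k+2)^2}\big(PR^{-1/k}\big)^{k+1},\label{eq:prune1}\\
Y\int_{\M_X(Y)}|f|^2\,d\alpha&\ll X^\eps\big(PR^{-1/k}\big)^2\min(Y,R)^{-1/k}.\label{eq:prune2}
\end{align}
\end{lemma}
\begin{proof}
If $Y\leq2\kappa^k$, then \eqref{eq:prune1} follows from \eqref{eq:mom1}. Otherwise let $0\leq j\leq r$ be maximal such that $(\kappa c)^k<Y/2$ for all $c\in\cV_{r-j+1}\cdots\cV_r$, and put $M=V^j$. Then $M^k\ll Y\ll(MV)^k$ and $f(\alpha)=\sum_cf_0((\kappa c)^k\alpha)$, where $f_0$ is the Weyl sum over $\cA(V,r-j)$.

For each $\alpha\in\M_X(Y)$ fix $a/d$ as in \eqref{eq:approx}. The integer $d$ has $O(1)$ prime factors exceeding $V$. Sorting the $c$ according to $(c,d)$ and applying H\"older's inequality, we get
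\begin{align}\notag
|f(\alpha)|^{k+1}\ll\sum_c\big(M/(c,d)\big)^k\,|f_0((\kappa c)^k\alpha)|^{k+1}.
\end{align}
Fix $c$ and one of its $O(1)$ divisors $c_0$, and put $q=(\kappa c)^k$. Let $\alpha,\alpha'$ have approximations $a/d,a'/d'$ with $(c,d)=(c,d')=c_0$, and suppose that $q(\alpha-\alpha')\in\Z$. The numbers $\alpha-\alpha'$ and $a/d-a'/d'$ differ by at most $2/(Ydd')<1/(qdd')$, so they are equal. Their denominator divides $(q,dd')$ and hence $(\kappa c_0)^k$. Thus $\alpha\mapsto q\alpha$ is at most $(\kappa c_0)^k$-to-one on the set where $(c,d)=c_0$. By \eqref{eq:mom1} it follows that
\begin{align}\notag
Y\int_{\M_X(Y)}|f|^{k+1}\,d\alpha\ll YM\int_0^1|f_0|^{k+1}\,d\alpha\ll V^{(k+2)^2}(PM)^{(k+1)/2}.
\end{align}
Since $PM\ll PY^{1/k}\asymp P^2R^{-2/k}$, this is \eqref{eq:prune1}.

By \eqref{eq:approx}, orthogonality and the divisor bound, the left-hand side of \eqref{eq:prune2} is
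\begin{align}\notag
\ll\frac{YR}X\sum_{d\leq R}\#\{x,x'\in\cA:d\mid\kappa^k(x^k-x'^k)\}\ll X^\eps\Big(P+\frac{P^2}R\Big).
\end{align}
As $P\asymp P^2R^{-2/k}Y^{-1/k}$ and $k\geq3$, this gives \eqref{eq:prune2}.
\end{proof}

We treat Theorems \ref{main} and \ref{below} together. For Theorem \ref{main}, let $k=k_1$ be the largest exponent and put $\vartheta=(1-1/k)/(\sigma-1/k)\leq1$. For Theorem \ref{below} we may then assume that $\sigma<1$, and we put $\vartheta=1$. Let $\eta>0$ be sufficiently small in terms of $k$, and set
\begin{align}\notag
\delta=\frac\eta{2k},\qquad T=n^\eta,\qquad H=\frac nT,\qquad Q=T^{2k^2},\qquad\beta=\sum_{j\geq2}\frac\vartheta{k_j}.
\end{align}
In both cases we have $t\geq3$, $k\geq\max(5,k_2,k_3)$ and
\begin{align}\label{eq:exponents}
1-\frac1k-\delta\leq\beta\leq1-\frac1k,\qquad\sum_{j\geq2}\frac\vartheta{k_j+1}\leq\frac{k-1}{k+1}.
\end{align}
The last inequality follows in the first case from $\frac1{k_j+1}\leq\frac k{k+1}\cdot\frac1{k_j}$, and in the second from $\frac1{k_j+1}=\frac1{k_j}-\frac1{k_j(k_j+1)}$.

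To ensure local solvability we introduce bounded multipliers. Let $\kappa$ be the product of the odd primes $p\leq k+1$ dividing $n-t$. Choose $\kappa_1\in\{\kappa,2\kappa\}$, $\kappa_2,\kappa_3\in\{1,2\}$ and $\kappa_j=1$ for $j>3$, in such a way that the number of odd $\kappa_j$ is congruent to $n-1$ modulo $4$. Let $y_j$ run over $\kappa_j\cA(V_j,r)$, where $r$ is even and $P_j=V_j^r$ satisfies
\begin{align}\notag
P_1^k\asymp n,\qquad P_j^{k_j}\asymp H\quad(j\geq2).
\end{align}
We take the constants here so small that $y_1^k\leq n/2$ and $\sum_{j\geq2}y_j^{k_j}\leq H$. Given $\eps>0$, we choose $r$ so large that the powers of $V_j$ coming from Theorem \ref{moments} and Lemma \ref{prune} are absorbed by $n^\eps$. Implied constants may depend on $\eps$, $\eta$, $r$ and the exponents. Put
\begin{align}\notag
f_j(\alpha)=\sum_{y_j}e(\alpha y_j^{k_j}),\qquad F=f_2\cdots f_t,\qquad\Pi'=P_2\cdots P_t,\qquad\Pi=P_1\Pi'.
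\end{align}
We have $f_j\ll P_j^{1-\vartheta}|f_j|^\vartheta$, and the measure $Y\,d\alpha$ on $\M_H(Y)$ has bounded mass. So H\"older's inequality, \eqref{eq:prune1} and \eqref{eq:exponents} give
\begin{align}\label{eq:F}
\Big(Y\int_{\M_H(Y)}|F|^\varrho\,d\alpha\Big)^{1/\varrho}\ll n^\eps\,\Pi'\Big(\frac YH\Big)^{\beta/2}\qquad\text{for }1\leq\varrho\leq\frac{k+1}{k-1}.
\end{align}

With $m=n-\sum_jy_j^{k_j}\asymp n$, our aim is a lower bound for
\begin{align}\notag
I=\sum_{y_1,\ldots,y_t}r_2(m)e^{-2\pi m/n}=\int_0^1\Theta(\alpha+i/n)f_1(\alpha)F(\alpha)e(-n\alpha)\,d\alpha.
\end{align}
Let $\M$ be the union of the disjoint arcs $|\alpha-a/d|\leq Q/n$ with $d\leq Q$ and $(a,d)=1$. Fix a smooth function $\psi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$, and put $\Theta^\flat(z)=\Theta(z)\psi(\Ht(z)/Q)$. By \eqref{eq:ht}, $\Theta^\flat(\alpha+i/n)$ vanishes on $\M$. Hence $I=I_1+I_2+I_3$, where
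\begin{itemize}
\item $I_1$ is the integral over $[0,1]$ with $\Theta^\flat$ in place of $\Theta$,
\item $I_2$ is the integral over the complement of $\M$ with $\Theta-\Theta^\flat$ in place of $\Theta$,
\item $I_3$ is the integral over $\M$.
\end{itemize}
The convexity barrier is crossed in the following lemma.

\begin{lemma}\label{minor}
One has $I_1\ll\Pi\,n^{\delta/2+\eps}\,T^{-1/(2k)}$.
\end{lemma}
\begin{proof}
For $g\in G$ with lower row $(c,d)$ put $\Phi(g)=(ci+d)^{-1}\Theta^\flat(gi)$. This function transforms under $\Gamma$ by $\chi_{-4}$. Since $\Theta$ has uniformly moderate growth, $\cS(\Phi)\ll Q^{O(1)}$. For $g_\alpha=u(\alpha)a(1/n)$ we have
\begin{align}\notag
\Phi(g_\alpha)=n^{-1/2}\Theta^\flat(\alpha+i/n),\qquad g_\alpha u(s)=g_{\alpha+s/n}.
\end{align}
Fix a Schwartz function $K$ whose Fourier transform equals $1$ on $[-1,1]$, and define
\begin{align}
W(g,\xi)&=\frac1T\int_\R\Phi(gu(s))K(s/T)e(-\xi s)\,ds,\notag\\
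E(g)&=1+\frac1T\int_\R|\Phi(gu(s))K(s/T)|^2\Big(1+\frac{s^2}{T^2}\Big)\,ds.\notag
\end{align}
The frequencies of $F$ lie in $[0,H]$, so $F(\alpha)=T^{-1}\int F(\alpha-s/n)K(s/T)\,ds$. Inserting this and shifting $\alpha$, we obtain
\begin{align}\label{eq:I1}
I_1=n^{1/2}\int_0^1F(\alpha)\Psi(\alpha)e(-n\alpha)\,d\alpha,\qquad\Psi(\alpha)=\sum_yW(g_\alpha,\xi_y)e(\alpha y^k).
\end{align}
Here $y$ runs over the range of $y_1$, and $\xi_y=1-y^k/n$.

By \eqref{eq:theta}, Lemma \ref{height} and Parseval's identity,
\begin{align}\label{eq:E}
E(g_\alpha)\ll n^\eps\Ht(\alpha+i/H),\qquad\int_0^1E(g_\alpha)\,d\alpha\ll n^\eps.
\end{align}
For the first bound we have split the $s$-integral into intervals of length $T$ and used $\Ht(\alpha+(j+i)/H)\ll(1+j^2)\Ht(\alpha+i/H)$.

Let $\nu=\lceil(k+1)/4\rceil$. Since $k\geq5$, we have
\begin{align}\label{eq:nu}
(k+1)/2\leq2\nu\leq4k/5\leq k-1.
\end{align}
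We claim that
\begin{align}\label{eq:J}
J:=\int_0^1|\Psi(\alpha)|^{2\nu}E(g_\alpha)^{1-\nu}\,d\alpha\ll n^\eps(P_1/T)^\nu.
\end{align}
Expanding the power gives $J=\sum_{\mathbf z}\int_0^1\phi_{\mathbf z}(g_\alpha)e(h_{\mathbf z}\alpha)\,d\alpha$, where $z_1,\ldots,z_{2\nu}$ run over the range of $y_1$ and
\begin{align}\notag
h_{\mathbf z}=\sum_{j\leq\nu}\big(z_j^k-z_{\nu+j}^k\big),\qquad\phi_{\mathbf z}(g)=E(g)^{1-\nu}\prod_{j\leq\nu}W(g,\xi_{z_j})\overline{W(g,\xi_{z_{\nu+j}})}.
\end{align}

The terms with $h_{\mathbf z}=0$ contribute
\begin{align}\label{eq:diag}
\int_0^1E(g_\alpha)^{1-\nu}\int_0^1\Big|\sum_yW(g_\alpha,\xi_y)e(\lambda y^k)\Big|^{2\nu}d\lambda\,d\alpha.
\end{align}
By Plancherel's theorem, $\int|W(g,\xi)|^2d\xi\leq E(g)/T$ and $\int|\partial_\xi W(g,\xi)|^2d\xi\ll TE(g)$. If $y/\kappa_1$ is restricted to a class modulo $q$, the points $\xi_y$ are $\gg q/P_1$ apart. The Sobolev--Gallagher inequality therefore bounds the sum of $|W(g,\xi_y)|^2$ over such a class by
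\begin{align}\notag
\ll\frac{P_1}q\int|W|^2\,d\xi+\int|W\,\partial_\xi W|\,d\xi\ll\Big(\frac{P_1}q+T\Big)\frac{E(g)}T.
\end{align}
This is \eqref{eq:W} up to normalization. By \eqref{eq:mom2} and \eqref{eq:nu}, the inner integral in \eqref{eq:diag} is $\ll n^\eps(P_1E(g_\alpha)/T)^\nu$. In view of \eqref{eq:E}, the contribution \eqref{eq:diag} is acceptable.

Now consider the terms with $h_{\mathbf z}\neq0$. The function $\phi_{\mathbf z}$ is $\Gamma$-invariant. Conjugation by $u(s)$ has norm $O(1+s^2)$ on the Lie algebra, and $E\geq1$. Hence $\cS(\phi_{\mathbf z})\ll Q^C$, with $C$ depending only on $k$. Let $N(h)$ be the number of $\mathbf z$ with $h_{\mathbf z}=h$. It vanishes unless $h\ll n$. Moreover $\sum_hN(h)\ll P_1^{2\nu}$, and $N(h)\leq N(0)\ll n^\eps P_1^\nu$ by \eqref{eq:mom1}. By Lemma \ref{spectral} and H\"older's inequality, these terms contribute
\begin{align}\notag
\ll Q^Cn^{-1/2+\eps}\sum_{h\neq0}N(h)\Lambda(h)\ll Q^Cn^{-3/8+\eps}P_1^{15\nu/8}\ll Q^Cn^{-1/40+\eps}P_1^\nu,
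\end{align}
since $P_1^\nu\ll n^{2/5}$ by \eqref{eq:nu}. As $\eta$ is small in terms of $k$, this proves \eqref{eq:J}.

Let $\varrho=2\nu/(2\nu-1)$, which is at most $(k+1)/(k-1)$ by \eqref{eq:nu}. H\"older's inequality in \eqref{eq:I1} gives
\begin{align}\notag
|I_1|\leq n^{1/2}J^{1/(2\nu)}\Big(\int_0^1|F(\alpha)|^\varrho E(g_\alpha)^{1-\varrho/2}\,d\alpha\Big)^{1/\varrho}.
\end{align}
We split the last integral into dyadic ranges $Y\leq\Ht(\alpha+i/H)<2Y$. By \eqref{eq:F} and \eqref{eq:E}, each range contributes
\begin{align}\notag
\ll n^\eps Y^{-\varrho/2}\big(\Pi'(Y/H)^{\beta/2}\big)^\varrho\ll n^\eps\big(\Pi'H^{-\beta/2}\big)^\varrho.
\end{align}
Thus $I_1\ll n^\eps\,\Pi\,P_1^{-1/2}H^{(1-\beta)/2}$, and the lemma follows from \eqref{eq:exponents}.
\end{proof}

\begin{lemma}\label{middle}
One has $I_2\ll\Pi\,n^{\delta/2+\eps}\,T^{-1}$.
\end{lemma}
\begin{proof}
By \eqref{eq:approx}, the integrand is supported where $Q\leq\Ht(\alpha+i/n)\leq n/Q^2$. Consider a range $Y\leq\Ht(\alpha+i/n)<2Y$ with $Q\leq Y\leq n/Q^2$, and put $R=(n/Y)^{1/2}\geq Q$. This range lies in $\M_n(Y)\cap\M_H(Y/T)$, and on it $\Theta\ll RY$ by \eqref{eq:theta}. Interpolation between \eqref{eq:prune1} and \eqref{eq:prune2}, with weight $2/(k-1)$ on the $L^2$ norm, gives
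\begin{align}\notag
\Big(Y\int_{\M_n(Y)}|f_1|^{(k+1)/2}\,d\alpha\Big)^{2/(k+1)}\ll n^\eps P_1R^{-1/k}Q^{-1/k^2}.
\end{align}
By H\"older's inequality and \eqref{eq:F} with $\varrho=(k+1)/(k-1)$, the range contributes
\begin{align}\notag
\ll n^\eps\,RY\cdot\frac TY\cdot P_1R^{-1/k}Q^{-1/k^2}\cdot\Pi'R^{-\beta}\ll n^\eps\,\Pi\,R^\delta\,T^{-1}.
\end{align}
Summing over dyadic $Y$ proves the lemma.
\end{proof}

\begin{lemma}\label{major}
For large $n$ one has $I_3\gg\Pi(\log n)^{-rt}$.
\end{lemma}
\begin{proof}
Write $S_l(a,d)=\sum_{x\bmod d}e(ax^l/d)$. Then $S_l(a,d)\ll d^{1-1/l}(a,d)^{1/l}$ by \cite[Theorem 4.2]{Va2}. For $\alpha=a/d+\lambda\in\M$, Poisson summation gives
\begin{align}\label{eq:poisson}
\Theta(\alpha+i/n)=\frac{S_2(a,d)^2}{2d^2(1/n-i\lambda)}+O(1).
\end{align}
The error term contributes $O(\Pi Q^3/n)$.

We first discard the denominators $d>L=(\log n)^B$, where $B$ is a large constant. Factor $y_1/\kappa_1$ into two products of $r/2$ primes, each at most $U\asymp P_1^{1/2}$. With $h=\kappa_1^k(x^k-x'^k)$, Cauchy--Schwarz and a splitting into classes modulo $d$ give
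\begin{align}\notag
|f_1(\alpha)|^2\ll U\sum_{x,x'\leq U}\Big|\sum_{z\leq U}e(\alpha hz^k)\Big|\ll U\sum_{x,x'\leq U}\Big(U\frac{(d,h)^{1/k}}{d^{1/k}}+Q^2\Big).
\end{align}
By the bound for $S_k$, a congruence $x^k\equiv b\pmod q$ has $O(q^{1-1/k+\eps})$ solutions. So $(d,h)^{1/k}$ is $O(d^\eps)$ on average, and $f_1(\alpha)\ll P_1d^{-1/(3k)}$. Next let $j\in\{2,3\}$. Then $Q\leq P_j$, because $k_j\leq k$. For $D\leq Q$, orthogonality and the divisor bound yield
\begin{align}\notag
\sum_{D<d\leq2D}\frac1d\sum_{a\bmod d}\Big|f_j\Big(\frac ad+\lambda\Big)\Big|^2\ll\frac{P_j^2}{D^2}\sum_{d\leq2D}\#\{x,x'\leq2D:d\mid\kappa_j^{k_j}(x^{k_j}-x'^{k_j})\}\ll P_j^2D^\eps.
\end{align}
Estimating the other $f_j$ trivially, we see that the $d>L$ contribute $O(\Pi L^{-1/(4k)}\log n)$.

For $d\leq L$ we open the sums $f_j$. Since $m\asymp n$,
\begin{align}\notag
\int_{|\lambda|\leq Q/n}\frac{e(-m\lambda)}{2(1/n-i\lambda)}\,d\lambda=\pi e^{-2\pi m/n}+O(1/Q).
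\end{align}
We apply the Siegel--Walfisz theorem and partial summation to one prime factor of each $y_j/\kappa_j$. These $d$ then contribute $\pi\Omega\sum_{d\leq L}A(d)+O(\Pi/L)$, where $\Omega=\sum_{y_1,\ldots,y_t}e^{-2\pi m/n}\asymp\Pi(\log n)^{-rt}$ and
\begin{align}\notag
A(d)=\sum_{\substack{a\bmod d\\(a,d)=1}}\frac{S_2(a,d)^2}{d^2}\,e\Big(-\frac{an}d\Big)\prod_{j=1}^t\frac1{\varphi(d)}\sum_{\substack{x\bmod d\\(x,d)=1}}e\Big(\frac{a(\kappa_jx)^{k_j}}d\Big).
\end{align}
The innermost sums are $O(d^{1/2+\eps})$ by \cite[Lemma 8.5]{Hu}, so $A(d)\ll d^{-3/2+\eps}$ uniformly in $n$. Thus $\sum_{d\leq L}A(d)=\prod_p\chi_p+o(1)$, where $\chi_p=1+O(p^{-4/3})$ is the $p$-adic density of the solutions of \eqref{eq:main} with $y_j\in\kappa_j\Z_p^\times$.

By Hensel's lemma, $\chi_p\gg_p1$ as soon as there are such $y_j$ with $p\nmid m$ for odd $p$, or with $m\equiv1\pmod4$ for $p=2$. For $p=2$, take $y_j=1$ whenever $\kappa_j$ is odd; our choice of the $\kappa_j$ gives $m\equiv1\pmod4$. For odd $p$, take $y_j=1$ for $j\geq2$, so that $m=n-t+1-y_1^k$. If $p\nmid n-t$, take $y_1=1$. If $p\mid n-t$ and $p\leq k+1$, then $p\mid y_1$ and $m\equiv1\pmod p$. If $p\mid n-t$ and $p>k+1$, take a unit $y_1$ with $y_1^k\not\equiv1\pmod p$. Hence $\prod_p\chi_p\gg1$, and the lemma follows for large $B$.
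\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{below}]
Since $\delta=\eta/(2k)$, Lemmas \ref{minor} and \ref{middle} give $I_1+I_2\ll\Pi\,n^{-\eta/(4k)+\eps}$. For small $\eps$, Lemma \ref{major} therefore shows that $I\gg\Pi(\log n)^{-rt}$. By H\"older's inequality and \eqref{eq:F} with $Y=1/2$ and $\varrho=1$, the solutions with $x_1x_2=0$ contribute
\begin{align}\notag
\ll\Big\|\sum_{x\leq\sqrt n}e(\alpha x^2)\Big\|_4\,P_1\,\Pi'^{1/4}\,\|F\|_1^{3/4}\ll\Pi\,n^{1/4+\eps}H^{-3\beta/8}.
\end{align}
This is negligible, because $\beta\geq4/5-\delta$. We conclude that
\begin{align}\notag
R(n)\gg\Pi(\log n)^{-rt}\gg n^{(1-\eta)\sigma}(\log n)^{-rt}
\end{align}
for all sufficiently large $n$. Theorem \ref{below} follows by fixing $\eta$ in terms of $k$. In the situation of Theorem \ref{main} we have $\beta=1-1/k$, so \eqref{eq:exponents} holds for every $\eta>0$, and we may take $\eta$ arbitrarily small.
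\end{proof}

\end{document}
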